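\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[hmargin=2.3cm,vmargin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Qz}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Fz}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\K}{\textup{K}}
\newcommand{\KM}{\textup{K}^{\textup{M}}}
\newcommand{\St}{\textup{St}}
\newcommand{\ol}{\overline}
\newcommand{\lwedge}{{\textstyle\bigwedge}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

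\begin{document}

\title[Constructing field isomorphisms from Milnor K-theory]{Constructing field isomorphisms from isomorphisms of Milnor K-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every field which is not algebraic over a finite or global field is determined by its Milnor K-ring. No finite generation is assumed: Any isomorphism between the rational Milnor K-rings of two such fields is, up to a scalar, induced by an isomorphism of their perfect closures. The restriction is necessary even for finitely generated fields, since we also prove that $\Qz(\sqrt{-11})$ and $\Qz(\sqrt{-19})$ have isomorphic Milnor K-rings. These results answer a question of Cadoret and Pirutka.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
The multiplicative group of a field says little about the field. Uchida \cite{Uch} and Hoshi \cite{Hoshi} showed that, for global fields, this changes once the valuations and their principal units are also given. Bruce and Takeishi \cite{BrTa} found that K-theory can supply such additional data. For a crossed product C*-algebra attached to a number field $K$, they locate $K^*$ modulo roots of unity inside a $\K_1$-group, use boundary maps to extract the valuations and the local unit groups, and then remove the ambiguity caused by roots of unity. In this way, a *-isomorphism of C*-algebras produces an isomorphism of fields.

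There is an older, purely algebraic problem of the same kind. The Milnor K-ring $\KM_*(F)$ of a field $F$ is the quotient of the tensor algebra of $F^*$ by the Steinberg relations $x\otimes(1-x)$ \cite{Mil}. Cadoret and Pirutka \cite[Question~1]{CP} asked whether $\KM_*(F)$ determines the isomorphism class of $F$. It is well known that some restriction is needed: The subfields of $\ol{\Qz}$ that are closed under taking all radicals have isomorphic multiplicative groups and trivial $\K_2$. The problem is to find the correct restriction.

Bogomolov and Tschinkel \cite{BoTs} reconstructed function fields of transcendence degree at least two over algebraically closed fields of characteristic zero. Cadoret and Pirutka \cite{CP} extended this to all algebraically closed and all finite ground fields. Over algebraically closed fields, and again in transcendence degree at least two, versions with finite coefficients appear in the recent preprints \cite{OAI1,OAI2}. The work closest to ours is that of Topaz \cite{Top}. He proved that $\KM_*(F)\otimes\Qz$ determines the perfect closure of $F$ whenever $F$ has transcendence degree at least five over its prime field, and that $\KM_*$ distinguishes finitely generated fields of transcendence degree at least two over the prime field. These theorems leave open the case of general fields of transcendence degree at most four. For instance, they do not apply to function fields of curves over $\ol{\Qz}$, to general algebraic extensions of $\Qz(t)$ or $\Fz_p(s,t)$, or to number fields.

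\subsection{Main results}
The \emph{Kronecker dimension} $\dim F$ is the transcendence degree of $F$ over its prime field, increased by one if $F$ has characteristic zero. Thus, $\dim F\leq 1$ if and only if $F$ is algebraic over a finite or global field. Isomorphisms of Milnor K-rings are always graded.

\begin{theorem}\label{thm:mainA}
Let $K$ and $L$ be fields, and suppose that $\dim K\geq 2$.
\begin{enumerate}[\upshape(i)]
\item We have $\KM_*(K)\cong\KM_*(L)$ if and only if $K\cong L$.
\item We have $\KM_*(K)\otimes\Qz\cong\KM_*(L)\otimes\Qz$ if and only if the perfect closures of $K$ and $L$ are isomorphic.
\end{enumerate}
\end{theorem}

We deduce this from Theorem~\ref{thm:main2}, which describes every isomorphism as in (ii). The bound in (ii) is optimal, because all fields of dimension one have the same rational Milnor K-ring (\S~\ref{sec:rational}). The integral Milnor K-ring of a number field is much richer, as it carries all the tame symbols, and the results of Hoshi and of Bruce and Takeishi might suggest that it determines the field. It does not.

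\begin{theorem}\label{thm:mainB}
The Milnor K-rings of $\Qz(\sqrt{-11})$ and $\Qz(\sqrt{-19})$ are isomorphic.
\end{theorem}

Hence, Kronecker dimension two is the exact threshold, both for arbitrary fields and for finitely generated fields. Our description of isomorphisms also realises the absolute Galois group of $\Qz$ as the symmetry group of a linear object.

\begin{corollary}\label{cor:Galois}
The group $\Gal(\ol{\Qz}/\Qz)$ is canonically isomorphic to the group of those automorphisms of $\KM_*(\ol{\Qz}(t))\otimes\Qz$ that fix the classes of $t$ and $1-t$.
\end{corollary}

\subsection{Outline of the proof}
The plan for Theorem~\ref{thm:mainA} is taken from \cite{BrTa}: We begin with an isomorphism $\phi$ between multiplicative groups modulo torsion, transport local data by means of boundary maps, and finally lift from the quotient by roots of unity. In our setting, $\phi$ is defined on $K^*\otimes\Qz$, and each step requires different tools.

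In the first step, we characterise the units and principal units of a valuation by the existence of a boundary map (Proposition~\ref{prop:valuations}). This rests on the theory of rigid elements \cite{AEJ}; a closely related local theory with rational coefficients is developed in \cite{Top}. The theorem of Ihara, Serre, and Tate on torsion points of curves then singles out the subfields of dimension one (Proposition~\ref{prop:base}).

At this point, Bruce and Takeishi can appeal to Hoshi's theorem. Our fields may have no discrete valuations, so we need a substitute, and this is the main new ingredient (Proposition~\ref{prop:line}). The images of $x$ and $1-x$ under $\phi$ parametrise a curve in $\Gm^2$. For constants $a$, the norms of the images of $x-a$ produce points on this curve whose differences are torsion in its Jacobian. Taking $a$ to be a large power of a fixed constant makes the height of these points large, and this forces the curve to be a line, up to an isogeny. Thus, heights take the place of the additional variables used in \cite{BoTs,CP,Top}. The remaining roots of unity are removed with the identity $x-y=(1-y)-(1-x)$, which is also central in \cite{BoTs,CP}.

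Theorem~\ref{thm:mainB} is based on the observation that the primary components of a single tame symbol are unrelated to each other. We match them one at a time, allowing components of the same place of one field to go to different places of the other, and we build the isomorphism of multiplicative groups at the same time. The argument is a back-and-forth construction. Koymans and Pagano \cite{KP} used this method to show that the same two fields have isomorphic maximal two-step nilpotent Galois groups, and our handling of quadratic reciprocity follows the small equivalences of \cite{PSCL}.

\subsection{Structure of the paper}
After the background in \S~\ref{sec:prelim}, we recover valuations and subfields in \S~\ref{sec:local}. The precise form of our reconstruction theorem is stated in \S~\ref{sec:line}, where its geometric part is proved. The lifting argument in \S~\ref{sec:lift} completes the proof of Theorem~\ref{thm:mainA}. Theorem~\ref{thm:mainB} is proved in \S~\ref{sec:NF}, which can be read independently. Automorphism groups are treated in \S~\ref{sec:aut}, and \S~\ref{sec:remarks} discusses what remains open in dimension one.

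\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
Let $F$ be a field. We write $\ol{F}$ for an algebraic closure of $F$, and $F^i$ for its perfect closure. The subfield of elements of $F$ that are algebraic over the prime field is denoted by $F_0$, and $F^\dagger:=F\setminus F_0$. The characteristic exponent of $F$ is $p$ in characteristic $p>0$, and is $1$ in characteristic zero.

Put $V_F:=F^*\otimes\Qz$, written additively, and let $[x]\in V_F$ be the class of $x\in F^*$. Then $[x]=[y]$ if and only if $x/y$ is a root of unity, and every element of $V_F$ is a rational multiple of some $[x]$. For a subfield $E\subseteq F$, we regard $V_E$ as a subspace of $V_F$. If $E$ is relatively algebraically closed in $F$, then $[x]\in V_E$ if and only if $x\in E$.

Valuations are Krull valuations, possibly trivial, taken up to equivalence. Any valuation extends to any larger field. For a valuation $v$ of $F$, with valuation ring $(\cO_v,\m_v)$ and residue field $\kappa(v)$, let $\cU_v^1\subseteq\cU_v\subseteq V_F$ be the subspaces spanned by the classes of $1+\m_v$ and $\cO_v^*$, respectively. Then $\cU_v/\cU_v^1=V_{\kappa(v)}$. We have $[x]\in\cU_v$ if and only if $x$ is a unit, and $[x]\in\cU_v^1$ if and only if $x$ is a unit whose residue is a root of unity. In particular, both conditions are compatible with restriction of $v$ to a subfield. We call $v$ \emph{large} if $\dim\kappa(v)\geq1$.

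\subsection{Milnor K-theory and rigid elements}
Let $\St_F\subseteq\lwedge^2V_F$ be the span of the elements $[x]\wedge[1-x]$ for $x\in F\setminus\{0,1\}$. Since $\KM_*(F)$ is graded-commutative, $\KM_*(F)\otimes\Qz$ is the quotient of $\lwedge^*V_F$ by the ideal generated by $\St_F$. Isomorphisms of rational Milnor K-rings are therefore the same as the following maps.

\begin{definition}
A \emph{Steinberg isomorphism} is a linear isomorphism $\phi\colon V_K\to V_L$ such that $(\lwedge^2\phi)(\St_K)=\St_L$.
\end{definition}

Nonzero rational multiples of Steinberg isomorphisms are Steinberg isomorphisms. Since $(1-x)^p=1-x^p$ in characteristic $p$, we have $V_{F^i}=V_F$ and $\St_{F^i}=\St_F$. The next lemma is the calculation that underlies the boundary maps in Milnor K-theory.

\begin{lemma}\label{lem:residue}
Let $v$ be a valuation of $F$. The image of $\St_F$ in $\lwedge^2(V_F/\cU_v^1)$ is $\St_{\kappa(v)}\subseteq\lwedge^2(\cU_v/\cU_v^1)$. It is nonzero if and only if $v$ is large.
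\end{lemma}
\begin{proof}
If $x$ or $1-x$ is not a unit, then one of $[x]$, $[1-x]$, and $[1-x]-[x]$ lies in $\cU_v^1$, so that $[x]\wedge[1-x]$ maps to zero. The remaining generators map onto the generators of $\St_{\kappa(v)}$. If $v$ is not large, then $V_{\kappa(v)}=0$. If $v$ is large, then $[c]\wedge[1-c]\neq0$, where $c=3$ in residue characteristic zero, and $c\in\kappa(v)$ is transcendental otherwise.
\end{proof}

\begin{lemma}\label{lem:dependent}
If $X,Y\in F^*$ and $[X]\wedge[Y]\in\St_F$, then $X$ and $Y$ are algebraically dependent over every subfield $E$ of $F$.
\end{lemma}
\begin{proof}
Otherwise, extend the $X$-adic valuation of $E(Y)(X)$ to a valuation $v$ of $F$. Then $[X]\notin\cU_v$ and $[Y]\in\cU_v\setminus\cU_v^1$, contradicting Lemma~\ref{lem:residue}.
\end{proof}

Valuations will be produced by the following theorem of Arason, Elman, and Jacob.

\begin{theorem}[{\cite[Theorem~2.16]{AEJ}, see also \cite[\S~2.2]{EP}}]\label{thm:AEJ}
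Let $T\subseteq H$ be subgroups of $F^*$ with $-1\in T$. Suppose that $T+zT\subseteq T\cup zT$ for all $z\in F^*\setminus H$. Then there are a subgroup $H_1\supseteq H$ of $F^*$ with $[H_1:H]\leq2$ and a valuation $v$ of $F$ such that $1+\m_v\subseteq T$ and $\cO_v^*\subseteq H_1$.
\end{theorem}

\subsection{Number-theoretic background}
Let $l$ be a field of dimension one. Then $\ol{l}$ is the algebraic closure of a global field, and we fix an absolute logarithmic Weil height $h$ on $\ol{l}$. We use the following standard facts, see \cite[Chapters~1, 2, and~9]{BG}.
\begin{enumerate}[(H1)]
\item The height induces a function on $V_{\ol{l}}$ with $h(q\xi)=|q|h(\xi)$ for $q\in\Qz$, and $h(\xi)>0$ for $\xi\neq0$.
\item A fixed rational function has values of bounded height on any set of bounded height on which it is defined. Nonzero polynomials of bounded degree with coefficients of bounded height have roots of bounded height.
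\item Let $X$ be a rational function on a smooth projective curve over $\ol{l}$ of positive genus. Then $h\circ X$ is bounded on any set of points, other than poles of $X$, whose differences are torsion in the Jacobian.
\end{enumerate}
Here, (H3) holds because the N\'eron--Tate height vanishes on torsion points.

\begin{lemma}\label{lem:height}
Let $C,C'\subseteq\Gm^2$ be irreducible closed curves over $\ol{l}$. As $\zeta$ ranges over the torsion points of $\Gm^2$ with $\zeta C'\neq C$, the first coordinates of the points of $C\cap\zeta C'$ have uniformly bounded height.
\end{lemma}
\begin{proof}
Let $G(X,Y)$ and $G'(X,Y)$ be irreducible equations for $C$ and $C'$. The claim is clear if one of them does not involve $Y$. Otherwise, the first coordinates in question are roots of the resultant of $G(X,Y)$ and $G'(\zeta_1^{-1}X,\zeta_2^{-1}Y)$ with respect to $Y$. This is a nonzero polynomial of bounded degree, whose coefficients are values of fixed polynomials at roots of unity. Now apply (H2).
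\end{proof}

\begin{theorem}[Ihara--Serre--Tate, see \cite{Lang}]\label{thm:IST}
An irreducible curve in $\Gm^2$ over $\ol{\Qz}$ that contains infinitely many torsion points satisfies an equation $X^mY^n=1$ with $(m,n)\in\Zz^2\setminus\{0\}$.
\end{theorem}

\section{Boundary maps, valuations, and base fields}\label{sec:local}

\subsection{Boundary pairs}
We turn the conclusion of Lemma~\ref{lem:residue} into a definition.

\begin{definition}
A \emph{boundary pair} for $F$ is a pair $(H,T)$ of subspaces $T\subseteq H\subseteq V_F$ such that the image of $\St_F$ in $\lwedge^2(V_F/T)$ is nonzero and contained in $\lwedge^2(H/T)$. Boundary pairs are ordered by inclusion in both entries.
\end{definition}

\begin{lemma}\label{lem:pair}
For every boundary pair $(H,T)$, there is a large valuation $v$ with $\cU_v\subseteq H$ and $\cU_v^1\subseteq T$.
\end{lemma}
\begin{proof}
Let $\psi\colon F^*\to V_F/T$ be the canonical map. Given distinct $x_1,x_2,x_3\in F$, the Steinberg relation for $(x_1-x_2)/(x_1-x_3)$ gives
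\[
\bigl(\psi(x_1-x_2)-\psi(x_1-x_3)\bigr)\wedge\bigl(\psi(x_2-x_3)-\psi(x_1-x_3)\bigr)\in\lwedge^2(H/T).
\]
Hence, the three vectors $\psi(x_i-x_j)$, $i<j$, either lie on an affine line or are congruent modulo $H/T$.

Choose $c\in F\setminus\{0,1\}$ such that $\alpha:=\psi(c)$ and $\beta:=\psi(1-c)$ are linearly independent. Then $\alpha,\beta\in H/T$. Let $z\in F^*$ be such that $\gamma:=\psi(z)\notin H/T$, so that $z\neq1,c$ and $\alpha,\beta,\gamma$ are linearly independent. The triples $(z,0,1)$ and $(z,0,c)$ show that
\[
\psi(z-1)=s\gamma\quad\text{and}\quad\psi(z-c)=t\gamma+(1-t)\alpha
\]
for some $s,t\in\Qz$. The triple $(z,1,c)$ gives these two vectors together with $\beta$. If the three are congruent modulo $H/T$, then $s=0$. If they lie on a line, then the first two coincide, because $\beta$ is not in the span of $\alpha$ and $\gamma$; in this case, $s=t=1$. Thus, $\psi(z-1)\in\{0,\psi(z)\}$.

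Since $\psi(-1)=0$ and $z$ was arbitrary, the preimages $\tilde{T}\subseteq\tilde{H}$ of $T$ and $H$ in $F^*$ satisfy the hypothesis of Theorem~\ref{thm:AEJ}. As $F^*/\tilde{H}$ is torsion-free, the group $H_1$ in that theorem equals $\tilde{H}$. We obtain a valuation $v$ with $\cU_v\subseteq H$ and $\cU_v^1\subseteq T$. The image of $\St_F$ is nonzero modulo $T$, hence modulo $\cU_v^1$, so $v$ is large by Lemma~\ref{lem:residue}.
\end{proof}

\begin{lemma}\label{lem:incomparable}
If $v$ and $v'$ are valuations of $F$ with $\cU_{v'}\subseteq\cU_v$ and $\cU_{v'}^1\subseteq\cU_v^1$, then $v=v'$.
\end{lemma}
\begin{proof}
A local ring is generated by its units, so $\cO_{v'}\subseteq\cO_v$, and hence $\m_v\subseteq\m_{v'}$. If $v\neq v'$, then some $m\in\m_{v'}$ is a unit for $v$. Let $\ol{m}\in\kappa(v)^*$ be its residue. By assumption, $1+j\ol{m}$ is a root of unity for every $j\in\Zz$. In particular, $\ol{m}$ is algebraic over the prime field. If $\kappa(v)$ has characteristic zero, then a complex absolute value gives a contradiction for large $j$. Otherwise, $\ol{m}$ is a root of unity, so that $m^n-1\in\m_v\subseteq\m_{v'}$ for some $n\geq1$. This contradicts $m\in\m_{v'}$.
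\end{proof}

\begin{proposition}\label{prop:valuations}
A Steinberg isomorphism $\phi\colon V_K\to V_L$ induces a bijection $v\leftrightarrow w$ between the large valuations of $K$ and those of $L$, characterised by $\phi(\cU_v)=\cU_w$ and $\phi(\cU_v^1)=\cU_w^1$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:residue}, \ref{lem:pair}, and~\ref{lem:incomparable}, the map $v\mapsto(\cU_v,\cU_v^1)$ is a bijection from the large valuations onto the minimal boundary pairs. These are preserved by $\phi$.
\end{proof}

\subsection{Base fields}
A \emph{base field} of $F$ is a relatively algebraically closed subfield of dimension one. An element $a\in F^*$ with $[a]\neq0$ lies in at most one base field, since such a field consists of all elements of $F$ that are algebraic over the field generated by $a$. In characteristic zero, $F_0$ is the only base field. In positive characteristic, every element of $F^\dagger$ lies in a base field, and if $a$ and $b$ are algebraically independent, then $a$, $b$, and $ab$ lie in three different base fields.

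For $\xi\in V_F$, let $\cS(\xi)$ be the set of large valuations $v$ of $F$ with $\xi\in\cU_v\setminus\cU_v^1$.

\begin{lemma}\label{lem:S}
If $k$ is a base field of $F$ and $0\neq\xi\in V_k$, then $\cS(\xi)$ is the set of valuations that are trivial on $k$. Conversely, if $\xi,\eta\in V_F$ are linearly independent and $\cS(\xi)=\cS(\eta)$, then $\xi,\eta\in V_k$ for some base field $k$.
\end{lemma}
\begin{proof}
The first claim holds because the residue field of a nontrivial valuation of $k$ is algebraic over a finite field.

For the second, we may assume that $\xi=[a]$ and $\eta=[b]$. Let $\Fz$ be the prime field. If $b$ were transcendental over $\Fz(a)$, then an extension of the $b$-adic valuation of $\Fz(a)(b)$ would lie in $\cS(\xi)\setminus\cS(\eta)$. By symmetry, each of $a$ and $b$ is algebraic over the field generated by the other. It remains to exclude the case where $\Fz=\Qz$ and both are transcendental. In that case, $\ol{\Qz}(a,b)\subseteq\ol{F}$ is the function field of a curve over $\ol{\Qz}$. Each of its places over $\ol{\Qz}$ extends to $\ol{F}$ and then restricts to a large valuation of $F$. At infinitely many of these places, the value of $a$ is a root of unity and $b$ is a unit. Since $\cS(\xi)=\cS(\eta)$, the value of $b$ there is a root of unity too. By Theorem~\ref{thm:IST}, $\xi$ and $\eta$ are linearly dependent, which is a contradiction.
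\end{proof}

\begin{proposition}\label{prop:base}
Let $\phi\colon V_K\to V_L$ be a Steinberg isomorphism, where $\dim K\geq2$. There is a bijection $k\leftrightarrow l$ between the base fields of $K$ and those of $L$, characterised by $\phi(V_k)=V_l$. The valuations that are trivial on $k$ correspond to those that are trivial on $l$. Moreover, $\dim L\geq2$ and $\phi(V_{K_0})=V_{L_0}$.
\end{proposition}
\begin{proof}
Let $k$ be a base field of $K$. The space $V_k$ is infinite-dimensional. By Proposition~\ref{prop:valuations} and Lemma~\ref{lem:S}, any two independent vectors in $\phi(V_k)$ lie in $V_l$ for a base field $l$, and $l$ is determined by either vector. Hence, $\phi(V_k)\subseteq V_l$ for a single $l$. Applying this to $\phi^{-1}$ gives equality and bijectivity, and the claim about valuations follows from Lemma~\ref{lem:S}. Since $V_k\neq V_K$, we have $l\neq L$, so that $\dim L\geq2$. A field of dimension at least two has characteristic zero if and only if it has exactly one base field. Thus, either $K_0$ and $L_0$ are corresponding base fields, or $V_{K_0}$ and $V_{L_0}$ are both zero.
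\end{proof}

\section{Reconstruction of the projective line}\label{sec:line}

\subsection{The main theorem}
The following result contains Theorem~\ref{thm:mainA}(ii).

\begin{theorem}\label{thm:main2}
Let $K$ and $L$ be fields with $\dim K\geq2$, and let $\phi\colon V_K\to V_L$ be a Steinberg isomorphism. Then there are a field isomorphism $\sigma\colon K^i\to L^i$ and $r\in\Qz^*$ such that
\[
\phi[x]=r[\sigma(x)]\quad\text{for all }x\in K^*.
\]
The pair $(\sigma,r)$ is unique in characteristic zero. In characteristic $p>0$, it is unique up to replacement by $(\mathrm{Frob}^n\circ\sigma,p^{-n}r)$ with $n\in\Zz$.
\end{theorem}

We keep these hypotheses until the end of \S~\ref{sec:lifting}, and we assume, as we may, that $K$ and $L$ are perfect. All uniqueness assertions will come from the next lemma.

\begin{lemma}\label{lem:unique}
Let $F$ be a perfect field of characteristic exponent $p$. Let $t,t'\in F^\dagger$ and $s\in\Qz^*$ satisfy $[t']=s[t]$ and $[1-t']=s[1-t]$. Then $s\in p^{\Zz}$ and $t'=t^s$.
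\end{lemma}
\begin{proof}
After replacing $t$ by $t^{p^j}$ for a suitable $j\in\Zz$, we have $s=m/n$ with $m$ and $n$ nonzero in $F$. The order of a root of unity is nonzero in $F$, so we may further assume that $t'^{\,n}=t^m$ and $(1-t')^n=(1-t)^m$. Then $t'$ is separable over the field generated by $t$, and the derivation $D=d/dt$ extends to $t'$. Logarithmic differentiation gives
\[
\frac{t'}{t}=\frac{n}{m}Dt'=\frac{1-t'}{1-t}.
\]
Hence, $t'=t$ and $s=1$.
\end{proof}

\subsection{The curve associated with a Steinberg relation}
The next proposition is our substitute for Hoshi's theorem.

\begin{proposition}\label{prop:line}
Let $k\leftrightarrow l$ be corresponding base fields, and let $x\in K\setminus k$. Then there are $t\in\ol{L}$, transcendental over $l$, and $r\in\Qz^*$ such that
\[
\phi[x]=r[t]\quad\text{and}\quad\phi[1-x]=r[1-t].
\]
\end{proposition}
\begin{proof}
\emph{Step 1: The curve.}
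Multiplying $\phi$ by a positive integer, we may assume that $\phi[x]=[X]$ and $\phi[1-x]=[Y]$ with $X,Y\in L^*$. These classes are linearly independent modulo $V_l$, since $[x]$ and $[1-x]$ are linearly independent modulo $V_k$. By Lemma~\ref{lem:dependent}, $(X,Y)$ is a generic point of an irreducible closed curve $C\subseteq\Gm^2$ over $\ol{l}\subseteq\ol{L}$. No nontrivial monomial in $X$ and $Y$ lies in $\ol{l}\cap L=l$. Hence, $C$ is not a coset of a subtorus, and its stabiliser in $\Gm^2(\ol{l})$ has finite order $N$.

The image $C_N$ of $C$ under the $N$-th power map has trivial stabiliser. Indeed, if $u^N$ stabilises $C_N$, then $uC=\zeta C$ for some $N$-torsion point $\zeta$, so that $u^N=(u\zeta^{-1})^N=1$. Replacing $(\phi,X,Y)$ by $(N\phi,X^N,Y^N)$, we may therefore assume that $C$ has trivial stabiliser.

Let $F:=\ol{l}(X,Y)$, and let $\tilde{C}$ be its smooth projective model. An element $f\in V_F$ has a divisor $\dv f$ of degree zero with rational coefficients, and $\dv f=0$ if and only if $f\in V_{\ol{l}}$. At each point $P$ outside the support of $\dv f$, it has a value $f(P)\in V_{\ol{l}}$, characterised by $f-f(P)\in\cU_P^1$. Define three disjoint finite subsets of $\tilde{C}$: At the points of $Z_0$, only $X$ is a nonunit; at those of $Z_1$, only $Y$ is a nonunit; and at those of $Z_\infty$, both are nonunits. Let $Z$ be their union.

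\emph{Step 2: Local data.}
Let $a\in k\setminus\{0,1\}$. Let $w$ be a valuation of $\ol{L}$ that is trivial on $l$, and let $v$ correspond to $w|_L$. Then $v$ is trivial on $k$, and Proposition~\ref{prop:valuations} gives the following four cases.
\begin{enumerate}[(a)]
\item If $v(x)>0$, then $[X]\notin\cU_w$, while $[Y]$ and $\phi[x-a]-\phi[a]$ lie in $\cU_w^1$.
\item If $v(1-x)>0$, then $[Y]\notin\cU_w$, while $[X]$ and $\phi[x-a]-\phi[1-a]$ lie in $\cU_w^1$.
\item If $v(x)<0$, then $[X]\notin\cU_w$, while $[Y]-[X]$ and $\phi[x-a]-[X]$ lie in $\cU_w^1$.
\item Otherwise, $[X],[Y]\in\cU_w$. In this case, $\phi[x-a]\in\cU_w$ if $v(x-a)=0$, and both $[X]-\phi[a]$ and $[Y]-\phi[1-a]$ lie in $\cU_w^1$ if $v(x-a)>0$.
\end{enumerate}
Thus, cases (a), (b), and (c) occur precisely when $w|_F$ is the valuation of a point of $Z_0$, $Z_1$, and $Z_\infty$, respectively. Each of these sets is nonempty, because we may start from an extension $v$ of the place $x=0$, $x=1$, or $x=\infty$ of $k(x)$.

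Lemma~\ref{lem:dependent}, applied to the image of $[x/a]\wedge[1-x/a]$, shows that $\phi[x-a]\in V_{F'}$ for a finite extension $F'\subseteq\ol{L}$ of $F$. Put
\[
f_a:=[F':F]^{-1}N_{F'/F}(\phi[x-a])\in V_F.
\]
This normalised norm is the identity on $V_F$. If an element of $V_{F'}$ lies in $\cU_{P'}$ for every place $P'$ above a point $P\in\tilde{C}$, then its norm lies in $\cU_P$, and the same holds with $\cU^1$ in place of $\cU$. Every such $P'$ extends to a valuation $w$ as above. Therefore,
\begin{equation}\label{eqn:values}
f_a=\phi[a]\ \text{ on }Z_0,\qquad f_a=\phi[1-a]\ \text{ on }Z_1,\qquad f_a-[X]=0\ \text{ on }Z_\infty.
\end{equation}
Let $-D$ be the part of $\dv[X]$ that is supported on $Z_\infty$. By \eqref{eqn:values} and (d), the divisor $\dv f_a+D$ is supported on
\[
\Sigma_a:=\{P\in\tilde{C}\setminus Z : [X(P)]=\phi[a]\text{ and }[Y(P)]=\phi[1-a]\}.
\]

\emph{Step 3: Points of large height.}
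Fix $b\in k^*$ with $[b]\neq0$. By (H1), $h(\phi[b^n])\to\infty$ as $n\to\infty$. The images in $C$ of two distinct points of $\Sigma_{b^n}$ differ by a torsion point $\zeta$. If $\zeta=1$, then this image is one of the finitely many singular points of $C$. If $\zeta\neq1$, then $\zeta C\neq C$, and Lemma~\ref{lem:height} applies. In both cases, $h(\phi[b^n])$ is bounded independently of $n$. Hence, there is $m\geq1$ with $|\Sigma_{b^n}|\leq1$ for all $n\geq m$.

Let $e:=\deg D$ and $g_n:=f_{b^n}-f_{b^m}$ for $n\geq m$. By \eqref{eqn:values}, $g_n$ is constant on each of the sets $Z_0$, $Z_1$, and $Z_\infty$. Its value is $(n-m)\phi[b]$ on $Z_0$, and is $0$ on $Z_\infty$. If $e=0$, then $\dv f_{b^n}=-D$ for all $n\geq m$, so that $g_{m+1}\in V_{\ol{l}}$. This contradicts the values just found. Thus, $e\neq0$, and for each $n\geq m$ the set $\Sigma_{b^n}$ consists of one point $P_n$, where
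\begin{equation}\label{eqn:Pn}
\dv g_n=e(P_n-P_m)\quad\text{and}\quad h(X(P_n))\to\infty.
\end{equation}
In particular, the divisors $P_n-P_m$ are torsion in the Jacobian. By (H3), $\tilde{C}$ has genus zero.

\emph{Step 4: There are three punctures.}
Suppose that one of $Z_0$, $Z_1$, and $Z_\infty$ contains two distinct points $Q$ and $Q'$. Choose a coordinate $s$ on $\tilde{C}$ with $s(Q)=0$ and $s(Q')=\infty$. By \eqref{eqn:Pn},
\[
g_n-e\left[\frac{s-s(P_n)}{s-s(P_m)}\right]\in V_{\ol{l}}.
\]
Since $g_n(Q)=g_n(Q')$, we get $[s(P_n)]=[s(P_m)]$ for all $n\geq m$. As $X$ is a rational function of $s$, (H2) shows that $h(X(P_n))$ is bounded, contradicting \eqref{eqn:Pn}.

Hence, there is a coordinate $t$ on $\tilde{C}$ for which $Z_0=\{0\}$, $Z_1=\{1\}$, and $Z_\infty=\{\infty\}$. Then $X=ct^r$ and $Y=c'(1-t)^{r'}$ with $c,c'\in\ol{l}{}^{\,*}$ and nonzero integers $r,r'$. By (b) and (a), $c$ and $c'$ are roots of unity, and $r=r'$ by (c).
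\end{proof}

\subsection{The exponent}
Any two elements of $K^\dagger$ lie outside a common base field. In particular, Proposition~\ref{prop:line} gives a pair $(t_x,r_x)$ for every $x\in K^\dagger$. Let $p$ be the characteristic exponent of $L$. By Lemma~\ref{lem:unique}, this pair is unique up to replacement by $(t_x^{p^n},p^{-n}r_x)$ with $n\in\Zz$.

\begin{lemma}\label{lem:exponent}
For all $x,y\in K^\dagger$, we have $r_x/r_y\in p^{\Zz}$.
\end{lemma}
\begin{proof}
Choose corresponding base fields $k\leftrightarrow l$ with $x,y\notin k$. After scaling $\phi$, we may assume that $r_x,r_y\in\Zz$. Let $C_x\subseteq\Gm^2$ be the curve over $\ol{l}$ parametrised by $\tau\mapsto(\tau^{r_x},(1-\tau)^{r_x})$, and define $C_y$ likewise.

Given $a\in k\setminus\{0,1\}$, extend the place $x=a$ of $k(x)$ to $K$, and extend the corresponding valuation of $L$ to $\ol{L}$. By case (d) above, the residue $c$ of $t_x$ satisfies $r_x[c]=\phi[a]$ and $r_x[1-c]=\phi[1-a]$. In particular, $c\in\ol{l}$. Thus, $C_x$ has a point whose coordinates have classes $\phi[a]$ and $\phi[1-a]$, and so does $C_y$. Since $h(\phi[a])$ is unbounded, Lemma~\ref{lem:height} implies that $C_x=\zeta C_y$ for a torsion point $\zeta$. Comparing generic points, we find a transcendental $t'\in\ol{L}$ with $r_y[t']=r_x[t_x]$ and $r_y[1-t']=r_x[1-t_x]$. The claim follows from Lemma~\ref{lem:unique}.
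\end{proof}

\section{Reconstruction of a field from data modulo roots of unity}\label{sec:lift}

\subsection{Removing the roots of unity}\label{sec:lifting}
By Lemma~\ref{lem:exponent}, we may scale $\phi$ and choose the pairs above so that $r_x=1$ for all $x\in K^\dagger$. By Lemma~\ref{lem:unique}, there is then a unique $\sigma(x)\in\ol{L}{}^{\,\dagger}$ with
\begin{equation}\label{eqn:sigma}
\phi[x]=[\sigma(x)]\quad\text{and}\quad\phi[1-x]=[1-\sigma(x)].
\end{equation}

\begin{lemma}\label{lem:bijection}
The map $\sigma$ is a bijection $K^\dagger\to L^\dagger$, and $\sigma(1-x)=1-\sigma(x)$ for all $x\in K^\dagger$.
\end{lemma}
\begin{proof}
Uniqueness gives the last identity. It also shows that $\sigma(x)$ is fixed by $\Gal(\ol{L}/L)$, so that $\sigma(x)\in L^\dagger$. By Proposition~\ref{prop:base}, the results of \S~\ref{sec:line} apply to $\phi^{-1}$. By \eqref{eqn:sigma} and Lemma~\ref{lem:unique}, its common exponent can also be taken to be $1$. The resulting map $L^\dagger\to K^\dagger$ is inverse to $\sigma$, again by uniqueness.
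\end{proof}

So far, $\sigma$ is only known to be multiplicative up to roots of unity. Let $\Omega$ denote the algebraic closure of the prime field in $\ol{K}$.

\begin{lemma}\label{lem:quotient}
If $x,y\in K$ and $1,x,y$ are linearly independent over $\Omega$, then $\sigma(x/y)=\sigma(x)/\sigma(y)$.
\end{lemma}
\begin{proof}
The elements $x$, $y$, $x/y$, and $(1-x)/(1-y)$ lie in $K^\dagger$. Put $X:=\sigma(x)$ and $Y:=\sigma(y)$. Since $\phi(V_{K_0})=V_{L_0}$, the elements $X/Y$ and $(1-X)/(1-Y)$ lie in $L^\dagger$. By \eqref{eqn:sigma}, there are roots of unity $\zeta$ and $\zeta'$ with
\[
\sigma^{-1}\Bigl(\frac{X}{Y}\Bigr)=\zeta\,\frac{x}{y}\quad\text{and}\quad\sigma^{-1}\Bigl(\frac{1-X}{1-Y}\Bigr)=\zeta'\,\frac{1-x}{1-y}.
\]
The second equation in \eqref{eqn:sigma}, applied to these two elements, gives
\[
[y-\zeta x]=\phi^{-1}[X-Y]=[(1-y)-\zeta'(1-x)].
\]
Thus, $(1-\zeta')+\zeta'x-y=\zeta''(y-\zeta x)$ for a root of unity $\zeta''$. Comparing coefficients, we get $\zeta'=1$, $\zeta''=-1$, and $\zeta=1$.
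\end{proof}

\begin{proposition}\label{prop:field}
The map $\sigma$ extends to a field isomorphism $K\to L$ with $\phi[u]=[\sigma(u)]$ for all $u\in K^*$.
\end{proposition}
\begin{proof}
Say that a statement holds for \emph{general} $y\in K^*$ if it holds whenever $1/y$ lies outside some fixed finite-dimensional $\Omega$-subspace of $\ol{K}$. Finitely many such statements can be satisfied simultaneously, because $K$ spans an infinite-dimensional subspace. The notion is invariant under multiplying $y$ by a fixed element of $K^*$, and general $y$ lie in $K^\dagger$.

Let $u\in K^\dagger$. If $1/y\notin\Omega+\Omega u$, then $1,uy,y$ are linearly independent over $\Omega$. By Lemma~\ref{lem:quotient}, $\sigma(uy)/\sigma(y)=\sigma(u)$ for general $y$. The elements $u\in K^*$ for which $\sigma(uy)/\sigma(y)$ is constant for general $y$ form a subgroup, on which this constant is multiplicative. Since $K^\dagger$ generates $K^*$, we obtain an extension of $\sigma$ to a homomorphism $K^*\to L^*$. It is surjective and induces $\phi$. Put $\sigma(0):=0$.

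Let $x,y\in K^*$. If $x/y\in K^\dagger$, then Lemma~\ref{lem:bijection}, applied to $x/(x+y)$, gives $\sigma(x+y)=\sigma(x)+\sigma(y)$. If $x/y\in K_0$, choose $z\in xK^\dagger$. By the first case,
\[
\sigma(x+y)+\sigma(z)=\sigma(x+y+z)=\sigma(x)+\sigma(y+z)=\sigma(x)+\sigma(y)+\sigma(z).
\]
Hence, $\sigma$ is additive.
\end{proof}

\subsection{Proofs of the reconstruction theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Existence follows from Proposition~\ref{prop:field}, after undoing the scaling of $\phi$. If $(\sigma',r')$ is a second pair, then Lemma~\ref{lem:unique} shows that $r/r'$ is a power of the characteristic exponent and that $\sigma'(x)=\sigma(x)^{r/r'}$ for all $x\in K^\dagger$. This determines $\sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainA}]
In both parts, the ``if'' direction is clear, and (ii) follows from Theorem~\ref{thm:main2}. For (i), an isomorphism $\KM_*(K)\to\KM_*(L)$ gives an isomorphism $\phi\colon K^*\to L^*$ whose rationalisation is a Steinberg isomorphism. Let $(\sigma,r)$ be as in Theorem~\ref{thm:main2}. In characteristic zero, we are done. In characteristic $p>0$, choose the pair so that $r$ is a $p$-adic unit. For $x\in K^*$, the equation $[\phi(x)]=r[\sigma(x)]$ shows that $\sigma(x)^m\in L$ for some $m$ prime to $p$. Since $\sigma(x)$ is purely inseparable over $L$, it lies in $L$. By symmetry, $\sigma(K)=L$.
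\end{proof}

\section{Two number fields with the same Milnor K-ring}\label{sec:NF}

In this section, $K:=\Qz(\sqrt{-11})$ and $L:=\Qz(\sqrt{-19})$, and $F$ stands for either field. The ring of integers $\cO_F$ is a principal ideal domain with unit group $\{\pm1\}$, and $2$ is inert in $F$. For a finite place $v$, let $F_v$ be the completion, let $q_v:=|\kappa(v)|$, and let $\pi_v\in\cO_F$ be a prime element for $v$. The place above $2$ is denoted by $v_2$. We use the following computation of tame kernels, due to Tate \cite[Appendix]{BaTa} for $K$ and to Ska{\l}ba \cite{Ska} for $L$.

\begin{theorem}\label{thm:tame}
The tame symbols $\partial_v(x,y)=(-1)^{v(x)v(y)}x^{v(y)}y^{-v(x)}\bmod\m_v$ define an injective map $\KM_2(F)\to\bigoplus_v\kappa(v)^*$.
\end{theorem}

Apart from this, we only need Kummer theory, Hilbert reciprocity, and the Chebotarev density theorem, see \cite{Neu}.

\subsection{Primary components of the tame symbols}
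A \emph{tame index} of $F$ is a pair $i=(\ell,v)$, where $v$ is a finite place and $\ell$ is a prime dividing $q_v-1$. Let $n_i$ be the largest power of $\ell$ dividing $q_v-1$, and put
\[
A_i:=F_v^*/(F_v^*)^{n_i}\quad\text{and}\quad R_i:=\kappa(v)^*/(\kappa(v)^*)^{n_i}.
\]
We identify $R_i$ with the image of the units in $A_i$. For any uniformiser $\pi$, we have $A_i=R_i\times\langle\pi\rangle$, where both factors are cyclic of order $n_i$. The tame symbol induces a pairing $\partial_i\colon A_i\times A_i\to R_i$, and $\kappa(v)^*=\prod_\ell R_{(\ell,v)}$. We add one further index $i_0:=(2,v_2)$, with $n_{i_0}:=2$ and $A_{i_0}:=F_{v_2}^*/(F_{v_2}^*)^2$.

Let $i$ and $j$ be tame indices of $K$ and $L$ with $n_i=n_j$. An isomorphism $A_i\to A_j$ is \emph{admissible} if it maps $R_i$ onto $R_j$ and the class of a uniformiser to the class of a uniformiser. It then intertwines $\partial_i$ and $\partial_j$, because the class of $-1$ in $R_i$ is trivial for odd $\ell$, and is the unique element of order two for $\ell=2$. For the index $i_0$, the admissible isomorphisms are those induced by isomorphisms between the completions of $K$ and $L$ at $2$. Both completions are the unramified quadratic extension of $\Qz_2$.

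For a finite set $I$ of indices containing $i_0$, put $S(I):=\{v : (2,v)\in I\}$ and
\[
A_I:=\prod_{i\in I}A_i,\qquad W_I:=A_I/A_I^2=\prod_{v\in S(I)}F_v^*/(F_v^*)^2.
\]
The product of the quadratic Hilbert symbols is a nondegenerate pairing $\langle\cdot,\cdot\rangle$ on $W_I$, and admissible isomorphisms preserve each of these symbols. Let $\Lambda_I\subseteq W_I$ be the image of the group of $S(I)$-units, and let
\[
E_I:=\{x\in F^* : n_i\text{ divides }v(x)\text{ for every index }i=(\ell,v)\notin I\}.
\]
Since $(2,v)$ is an index for every $v$, each element of $E_I$ is the product of an $S(I)$-unit and a square.

\begin{lemma}\label{lem:Lagrangian}
We have $\Lambda_I^\perp=\Lambda_I$. An element of $E_I$ with trivial image in $W_I$ is a square in $F$.
\end{lemma}
\begin{proof}
Let $S:=S(I)$. If an $S$-unit is a square at all places in $S$, then its square root generates an unramified extension of $F$, which is trivial since $F$ has class number one. This proves the second claim and shows that $\dim_{\Fz_2}\Lambda_I=|S|+1$. Now $\dim_{\Fz_2}W_I=2|S|+2$, and $\Lambda_I\subseteq\Lambda_I^\perp$ by Hilbert reciprocity.
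\end{proof}

\begin{lemma}\label{lem:approx}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item The image of $E_I$ in $A_I$ is the preimage of $\Lambda_I$.
\item Let $\ell$ be an odd prime, and let $\Sigma$ be a finite set of finite places. There is $z\in E_I$ with trivial image in $A_I$ that is a unit at all places in $\Sigma$ and has valuation prime to $\ell$ at some place.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell$ be any prime. Choose a multiple $m$ of $2\ell$ that is divisible by high powers of the residue characteristics of the places occurring in $I$. Then $G:=(\cO_F/m\cO_F)^*$ maps onto the subgroup of $A_I$ formed by the classes of local units. Let $G_0$ be the kernel of the norm map $G\to(\Zz/2\ell\Zz)^*$. This is a proper subgroup, since $F$ has no root of unity of order $2\ell$. Each class in $G$ contains infinitely many prime elements. If $\pi$ is a prime element of norm $q$ with class in $G\setminus G_0$, then $(q-1)/2$ is prime to $\ell$, and $\pi^{q-1}\in E_I$.

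(i) Let $B$ be the image of $E_I$ in $A_I$, and let $B_\ell\subseteq A_{I,\ell}$ be the $\ell$-primary parts. For $\pi$ as above, $B_\ell$ contains the image of $\pi^2$ in $A_{I,\ell}$. Since $G\setminus G_0$ generates $G$, it contains all squares of unit classes. For $(\ell,v)\in I$, let $e$ be the prime-to-$\ell$ part of $q_v-1$. Then $\pi_v^e\in E_I$, so $B_\ell$ also contains the image of $\pi_v$. As $\ell$ was arbitrary and $-1\in E_I$, we conclude that $B$ contains $A_I^2$ and has image $\Lambda_I$ in $W_I$.

(ii) Choose non-associate prime elements $\pi$ and $\pi'$ outside $\Sigma$, of norms $q$ and $q'$, with the same class in $G\setminus G_0$. Then $z:=(\pi/\pi')^{(q-1)(q'-1)}$ is as required.
\end{proof}

\subsection{Partial isomorphisms}
A subgroup $M\subseteq F^*$ is \emph{saturated} if $F^*/M$ is torsion-free. If $M$ is also finitely generated, then $F^*/M$ is free abelian, because $F^*/\{\pm1\}$ is.

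\begin{definition}
A \emph{partial isomorphism} consists of the following data:
\begin{enumerate}[\upshape(a)]
\item finite sets $I$ and $J$ of indices of $K$ and $L$, both containing $i_0$, a bijection $\theta\colon I\to J$ with $\theta(i_0)=i_0$ and $n_{\theta(i)}=n_i$, and admissible isomorphisms $\psi_i\colon A_i\to A_{\theta(i)}$, such that $\psi:=\prod_i\psi_i$ carries $\Lambda_I$ onto $\Lambda_J$;
\item finitely generated saturated subgroups $M\subseteq K^*$ and $N\subseteq L^*$ with $2\in M\subseteq E_I$ and $2\in N\subseteq E_J$, and an isomorphism $\phi\colon M\to N$ with $\phi(2)=2$, such that $\phi(x)=\psi(x)$ in $A_J$ for all $x\in M$.
\end{enumerate}
\end{definition}

An isomorphism between the completions at $2$ gives a partial isomorphism with $I=J=\{i_0,(3,v_2)\}$ and $M=N=\langle-1,2\rangle$. We show that both (a) and (b) can always be enlarged.

\begin{lemma}\label{lem:addindex}
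For every index $i\notin I$ of $K$, a partial isomorphism extends to one with index set $I\cup\{i\}$ and the same map $\phi$.
\end{lemma}
\begin{proof}
Write $i=(\ell,v)$ and $n=n_i$. The image of $E_I$ in $A_i$ lies in $R_i$. Fix a place of $\ol{\Qz}$ above $v$. The power residue symbol $u\mapsto u^{(q_v-1)/n}$ then gives an isomorphism $\chi\colon R_i\to\mu_n\subseteq\ol{\Qz}$. It sends a $v$-adic unit $u\in K$ to $\tau(u^{1/n})/u^{1/n}$, where $\tau$ is a Frobenius element at the chosen place. We use the same description for places of $L$. By Kummer theory, if $E$ is a number field containing $\mu_n$ and $b_1,\dots,b_r\in E^*$ are independent modulo $\ell$-th powers, then
\begin{equation}\label{eqn:Kummer}
\Gal\bigl(E(b_1^{1/n},\dots,b_r^{1/n})/E\bigr)=\mu_n^r.
\end{equation}

Suppose first that $\ell$ is odd. Let $a_1,\dots,a_r$ be a basis of $M$ modulo $\pm1$, and put $b_k:=\phi(a_k)$. Since $N$ is saturated, the $b_k$ are independent modulo $\ell$-th powers in $L$. They remain so in the abelian extension $E:=L(\mu_{\ell n})$, because $\mu_\ell\not\subseteq L$ implies that no extension $L(b^{1/\ell})$ of degree $\ell$ is normal. As $[E:L(\mu_n)]=\ell$, some $\tau\in\Gal(E/L)$ fixes $\mu_n$ pointwise but not $\mu_{\ell n}$. By \eqref{eqn:Kummer}, we can extend $\tau$ so that
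\begin{equation}\label{eqn:tau}
\tau(b_k^{1/n})=\chi(a_k)\,b_k^{1/n}\quad\text{for }1\leq k\leq r.
\end{equation}
By the Chebotarev density theorem, $\tau$ is a Frobenius element at infinitely many places $w$ of $L$. Choose such a $w$ that does not occur in $J$, and at which $2\ell$ and all $b_k$ are units. Then $j:=(\ell,w)$ is a tame index with $n_j=n$, and the power residue symbols give an isomorphism $\rho\colon R_i\to R_j$ with $\rho(a_k)=b_k$. Extend $\rho$ to $\psi_i$ by $\pi_v\mapsto\pi_w$. Since $W_I$ and $\Lambda_I$ are unchanged, this is the required extension.

Now suppose that $\ell=2$, so that $v\neq v_2$. Let $2,a_1,\dots,a_s$ be a basis of $M$ modulo $\pm1$. By saturation and Lemma~\ref{lem:Lagrangian}, the elements $-1,2,a_1,\dots,a_s$ are independent in $\Lambda_I$. By Lemma~\ref{lem:approx}(i), we can complete them to a basis of $\Lambda_I$ by elements $a_{s+1},\dots,a_r\in E_I$. Put $b_k:=\phi(a_k)$ for $k\leq s$, and choose $b_k\in E_J$ with $b_k=\psi(a_k)$ in $W_J$ for $k>s$. Then $-1,2,b_1,\dots,b_r$ is a basis of $\Lambda_J$.

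The Galois extension $Q:=\Qz(\mu_{2n},2^{1/n})$ of $\Qz$ is unramified at all odd primes. Hence, $\Gal(LQ/L)=\Gal(Q/\Qz)$, and the quadratic subfields of $Q$ are contained in $\Qz(\sqrt{-1},\sqrt{2})$. It follows that $b_1,\dots,b_r$ are independent modulo squares in $E:=LQ$. Restrict the Frobenius element at our place above $v$ to $Q$, and regard it as an element $\tau\in\Gal(E/L)$. Extend $\tau$ so that \eqref{eqn:tau} holds, and choose $w$ as before. Then $q_w\equiv q_v\bmod 2n$, so that $j:=(2,w)$ has $n_j=n$. The power residue symbols give an isomorphism $\rho\colon R_i\to R_j$ that sends $-1,2,a_1,\dots,a_r$ to $-1,2,b_1,\dots,b_r$.

For $a\in E_I$, Hilbert reciprocity shows that the pairing $\langle a,\pi_v\rangle$ in $W_I$ is trivial if and only if $a$ is a square in $R_i$. The same holds for $E_J$ and $\pi_w$. Thus, $\psi(\pi_v)$ and $\pi_w$ have the same pairing with a basis of $\Lambda_J$. By Lemma~\ref{lem:Lagrangian}, there is an $S(J)$-unit $\varepsilon$ with $\psi(\pi_v)=\varepsilon\pi_w$ in $W_J$. Extend $\rho$ to $\psi_i$ by $\pi_v\mapsto\varepsilon\pi_w$. Then $\psi\times\psi_i$ carries the generators $-1,2,a_1,\dots,a_r,\pi_v$ of $\Lambda_{I\cup\{i\}}$ to the generators $-1,2,b_1,\dots,b_r,\varepsilon\pi_w$ of $\Lambda_{J\cup\{j\}}$, and it is compatible with $\phi$.
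\end{proof}

\begin{lemma}\label{lem:addelement}
For every $x_0\in K^*$, a partial isomorphism extends to one with $x_0$ in the domain of $\phi$.
\end{lemma}
\begin{proof}
Assume that $x_0\notin M$. Since $K^*/M$ is free abelian, there is $x\in K^*$ such that $M\times x^{\Zz}$ is saturated and contains $x_0$. After applying Lemma~\ref{lem:addindex} finitely many times, we have $x\in E_I$. By Lemma~\ref{lem:approx}(i), there is $y\in E_J$ with $y=\psi(x)$ in $A_J$. If $y\in N(L^*)^2$, then the image of $x$ in $W_I$ lies in the image of $M$, so that $x\in M(K^*)^2$ by Lemma~\ref{lem:Lagrangian}. This is false. Hence, the class of $y$ in the free abelian group $L^*/N$ is the $d$-th power of a primitive element for some odd $d$.

Let $\Sigma$ be the finite set of places at which $y$ or some element of $N$ is a nonunit. For each prime $\ell$ dividing $d$, choose $z_\ell\in E_J$ as in Lemma~\ref{lem:approx}(ii), in such a way that the supports of their divisors are disjoint from $\Sigma$ and from each other. Put $y':=y\prod_{\ell\mid d}z_\ell$. Then $y'\in E_J$ and $y'=\psi(x)$ in $A_J$. Suppose that $y'\in N(L^*)^\ell$ for some prime $\ell$. Comparing the prime factors in $\Sigma$ gives $y\in N(L^*)^\ell$, so that $\ell$ divides $d$. Comparing the other prime factors shows that all valuations of $z_\ell$ are divisible by $\ell$, which is a contradiction. Thus, $N\times(y')^{\Zz}$ is saturated, and we put $\phi(x):=y'$.
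\end{proof}

\subsection{Proof of Theorem~\ref{thm:mainB}}
The definition of a partial isomorphism is symmetric in $K$ and $L$, and both fields have countably many elements and indices. Applying Lemmas~\ref{lem:addindex} and~\ref{lem:addelement} alternately on the two sides, we obtain an increasing sequence of partial isomorphisms that exhausts all of them. Its union consists of a group isomorphism $\phi\colon K^*\to L^*$, a bijection $\theta$ between the tame indices, and admissible isomorphisms $\psi_i$ compatible with $\phi$. In particular,
\[
\partial_{\theta(i)}(\phi(x),\phi(y))=\psi_i(\partial_i(x,y))
\]
for all $x,y\in K^*$ and all tame indices $i$. By Theorem~\ref{thm:tame}, the kernel of $F^*\otimes F^*\to\KM_2(F)$ is the common kernel of the maps $\partial_i$. Hence, $\phi\otimes\phi$ carries this kernel for $K$ onto that for $L$. Since the relations of the Milnor K-ring are generated in degree two, $\phi$ extends to an isomorphism $\KM_*(K)\to\KM_*(L)$.\qed

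\section{Application: Automorphism groups}\label{sec:aut}

Taking $K=L$ in Theorem~\ref{thm:main2} gives the following description.

\begin{proposition}\label{prop:aut}
Let $K$ be a field with $\dim K\geq2$. The automorphism group of $\KM_*(K)\otimes\Qz$ is $\Aut(K)\times\Qz^*$ in characteristic zero. In characteristic $p>0$, it is the quotient of $\Aut(K^i)\times\Qz^*$ by the subgroup generated by $(\mathrm{Frob},p^{-1})$.
\end{proposition}

\begin{proof}[Proof of Corollary~\ref{cor:Galois}]
Let $(\sigma,r)\in\Aut(\ol{\Qz}(t))\times\Qz^*$. By Lemma~\ref{lem:unique}, the corresponding automorphism fixes $[t]$ and $[1-t]$ if and only if $r=1$ and $\sigma(t)=t$. The automorphisms of $\ol{\Qz}(t)$ that fix $t$ form the group $\Gal(\ol{\Qz}/\Qz)$, so the claim follows from Proposition~\ref{prop:aut}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Classification by rational Milnor K-theory}\label{sec:rational}
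If $\dim F=0$, then $V_F=0$. If $\dim F=1$, then $V_F$ has countably infinite dimension. In this case, $\KM_2(F)$ is torsion, because this holds for global fields \cite{BaTa,Gar} and $F$ is a directed union of global fields. Together with Theorem~\ref{thm:mainA}, this gives a classification of all fields: We have $\KM_*(K)\otimes\Qz\cong\KM_*(L)\otimes\Qz$ if and only if $K^i\cong L^i$ or $\dim K=\dim L\leq1$.

\subsection{Comparison with the C*-algebraic setting}
In \cite{BrTa}, the primitive ideal space labels the boundary maps by the primes of the number field. Milnor K-theory comes with no such labelling. In dimension at least two, Proposition~\ref{prop:valuations} reconstructs one, using residue fields whose multiplicative groups are not torsion. For a number field, all residue fields are finite, and the bijection $\theta$ in \S~\ref{sec:NF} is free to separate the primary components of a place. This explains why Theorem~\ref{thm:mainB} is consistent with the rigidity theorems in \cite{BrTa,Hoshi}.

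\subsection{Integral Milnor K-theory in dimension one}
We have not classified the fields of dimension one by their integral Milnor K-rings. In particular, we do not know whether two non-isomorphic global function fields can have isomorphic Milnor K-rings. The construction in \S~\ref{sec:NF} controls only the part of $\KM_2$ that is seen by local symbols, and a general classification would also have to take the wild kernel into account.

\end{document}
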